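\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{rmk}{\begin{rem}\rm}{\end{rem}}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\LG}{\mathcal L(G)}
\newcommand{\R}{\mathbb R^d}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\E}{\mathsf E}
\newcommand{\e}{\varepsilon}
\newcommand{\un}{\mathbf 1}
\newcommand{\rk}{{\rm rk}}

\begin{document}

\title[H\"ormander multipliers on group algebras]{Weak type $(1,1)$ H\"ormander multipliers on group von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Mathematics Subject Classification:} Primary: 46L52, 42B15. Secondary: 43A22, 46L53}
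\thanks{{\it Key words:} Noncommutative $L_p$-spaces, group von Neumann algebras, cocycles, Fourier multipliers, weak type estimates, atoms}

\begin{abstract}
We consider Fourier multipliers on the von Neumann algebra of a unimodular group whose symbols are lifted from $\R$ by a cocycle. We prove that they are of weak type $(1,1)$ under a H\"ormander condition of order $\sigma>\max\{d/2,d-1\}$. This solves a problem of Junge, previously settled for radial symbols on discrete amenable groups. The classical order $\sigma>d/2$ suffices if the symbol is radial, or if the group is discrete and amenable. Finally, we show that for $d\geq3$ the order $d-1$ cannot be lowered in general, even if one only asks for boundedness on all $L_p$ with $1<p<\infty$.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction and preliminaries}

Fix a nonnegative radial $C^\infty$ function $\varphi$ on $\R$, supported in $\{\frac12\le|\xi|\le2\}$, whose dyadic dilates add up to $1$ away from the origin. For a continuous function $m$ on $\R\setminus\{0\}$ and $\sigma>0$, put
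$$\|m\|_{2,\sigma}=\sup_{j\in\mathbb Z}\|m(2^j\cdot)\varphi\|_{H_2^\sigma(\R)}.$$
By H\"ormander's theorem \cite{Hor}, if this quantity is finite for some $\sigma>\frac d2$, then the Fourier multiplier with symbol $m$ is of weak type $(1,1)$, hence bounded on $L_p(\R)$ for $1<p<\infty$.

Our subject is the same endpoint estimate on the von Neumann algebra $\LG$ of a unimodular locally compact group $G$. A $d$-dimensional cocycle consists of a continuous homomorphism $\alpha:G\to O(d)$ and a continuous map $b:G\to\R$ with $b(gh)=b(g)+\alpha_gb(h)$. Equivalently, $\theta_g(\xi)=\alpha_g\xi+b(g)$ is an action of $G$ by isometries. The multiplier associated to $m$ is
$$T_m:\ \lambda(g)\longmapsto m(b(g))\,\lambda(g).$$
These operators were introduced by Junge, Mei and Parcet \cite{JMP1}, who obtained $L_p$ and BMO estimates. As reported in \cite{CCP}, Junge asked in 2010 for their weak type $(1,1)$ boundedness. Cadilhac, Conde-Alonso and Parcet \cite[Theorem~C]{CCP} proved it when $G$ is discrete and amenable and $m$ is a radial Mikhlin symbol of order $[\frac d2]+1$. To our knowledge this is the best previous result.

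\medskip

Two difficulties stand in the way of the general case. The first is that the weak type theory of operator-valued singular integrals \cite{Par,CCP,HWWX} is built on the dyadic filtration of $L_\infty(\R)\overline\otimes\M$. The rotations $\alpha_g$ do not respect this filtration, and the transference used in \cite{CCP} to reach $\LG$ requires amenability. The second is that
$$m(b(g^{-1}h))=m\big(\alpha_g^{-1}(b(h)-b(g))\big)$$
depends on the rotation $\alpha_g$ when $m$ is not radial. Rows and columns then behave differently, and we will see that this raises the amount of smoothness required.

\medskip

We have two main results. The first (Theorem \ref{thm:main}) states that, for every group and every cocycle of dimension $d\ge2$, $T_m$ is of weak type $(1,1)$ as soon as
\begin{equation}\label{eq:hyp}
\|m\|_{2,\sigma}+\sup_{r>0}\|m(r\cdot)\|_{H_2^\rho(\Sp)}<\infty\quad\text{for some }\sigma>\frac d2,\ \ \rho>d-\frac32 .
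\end{equation}
The second term can be dropped if $m$ is radial, if $G$ is discrete and amenable, or if $\sigma>d-1$. Thus either one of the two restrictions in \cite{CCP} can be removed at no cost, and both can be removed at the order $d-1$.

The second result (Theorem \ref{thm:sharp}) is that for $d\ge3$ the orders $d-\frac32$ and $d-1$ are optimal. For symbols in a H\"older class we also find the critical order for each $L_p$. It is $(2d-3)|\frac12-\frac1p|$, in place of the classical $d|\frac12-\frac1p|$. We do not decide what happens exactly at the critical orders. As we understand it, \cite[Theorem~B1]{JMP2} asserts $L_p$-boundedness for all cocycles under a Sobolev condition of order $\frac d2+\e$. Our example shows that for $d\geq 3$ such a statement needs a further hypothesis on $m$ or on $\alpha$. No result of \cite{JMP2} is used below.

\medskip

Our estimate of atoms is in the style in which Xia and Xiong \cite{XX} handle operator-valued Triebel-Lizorkin spaces at $p=1$. They treat columns and rows separately, and they replace maximal functions by Hilbert-valued multipliers and by atoms with a support condition and an $L_2$ size condition. On such atoms the Plancherel formula and the Cauchy-Schwarz inequality are enough. We use similar estimates for the Hilbert-valued symbol formed by all the rotations of $m$. Only its pointwise Hilbert norm enters the main estimate of atoms, which is the reason why we reach the sharp order.

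Our atoms are martingale atoms, in the spirit of \cite{BCPY}, and come from the Gundy decomposition of Parcet and Randrianantoanina \cite{PR}. The filtration is given by a randomly placed grid in the frequency space, on which $G$ acts preserving a probability measure. This is what removes amenability. Random grids and shifted grids are familiar devices \cite{NTV,Mei}, as is the factorization of Sobolev kernels used for Schur multipliers \cite{BS,CGPT}. Parcet and Rogers \cite{PRo} showed earlier that rotations can destroy the boundedness of a nonsmooth multiplier, the directional Hilbert transform.

\subsection*{Noncommutative $L_p$-spaces}
All von Neumann algebras carry a normal semifinite faithful trace, always denoted by $\tau$; see \cite{PX,FK}. For a measurable operator $y$ and $u\ge0$, write $\tau(|y|>u)=\tau(\un_{(u,\infty)}(|y|))$ and
$$\|y\|_{1,\infty}=\sup_{u>0}u\,\tau(|y|>u),\qquad \rk(y)=\tau(|y|>0).$$
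We have $\rk(yez)\le\tau(e)$ for a projection $e$, and
\begin{equation}\label{eq:subadd}
\tau(|y+z|>u+v)\le\tau(|y|>u)+\tau(|z|>v),\qquad u,v\ge0.
\end{equation}
By \eqref{eq:subadd} and Chebyshev's inequality, bounds on $\|\cdot\|_{1,\infty}$ pass to limits in $L_2$. Choosing levels proportional to $\|y_i\|_{1,\infty}^{1/2}$ in \eqref{eq:subadd}, we get
\begin{equation}\label{eq:triangle}
\Big\|\sum_iy_i\Big\|_{1,\infty}^{\frac12}\le\sum_i\|y_i\|_{1,\infty}^{\frac12}
\end{equation}
for every series converging in $L_2$.

\subsection*{Fourier analysis}
Let $\M$ be a semifinite von Neumann algebra and $\A=\M\overline\otimes\LG$, where $\LG$ has its Plancherel trace. The Fourier transform $x\mapsto\widehat x$ identifies $L_2(\A)$ with $L_2(G;L_2(\M))$, and $T_m$ multiplies $\widehat x$ by $m\circ b$. We denote by $\|T_m\|_{\rm w}$ the least $C$ such that
$$\|T_mx\|_{1,\infty}\le C\|x\|_1\quad\text{for all $\M$ and all }x\in L_1(\A)\cap L_2(\A).$$
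We always set $m(0)=0$. Another value would add a multiple of a conditional expectation if the subgroup $\{b=0\}$ is open, and nothing otherwise. The closure of $\alpha(G)$ in $O(d)$ is denoted by $K$.

With $\langle\eta\rangle=(1+|\eta|^2)^{1/2}$, the norm of $H_2^\sigma(\R)$ is $\|\langle\cdot\rangle^\sigma\widehat F\|_2$. Compact groups and the sphere $\Sp$ carry their invariant probability measures. For $d\ge2$, the space $\mathcal H_n$ of spherical harmonics of degree $n$ has dimension $D_n\approx(1+n)^{d-2}$. These spaces are pairwise inequivalent irreducible representations of $O(d)$, and of $SO(d)$ if $d\ge3$. If $f=\sum_nf_n$ with $f_n\in\mathcal H_n$, then $\|f\|_{H_2^\rho(\Sp)}^2=\sum_n(1+n)^{2\rho}\|f_n\|_2^2$.

The constants implicit in $\lesssim$ and $\approx$ may depend on $d$, on the exponents and on fixed cut-off functions. Any other dependence is indicated.

\medskip

Section \ref{sec:atoms} contains a weak type criterion in terms of atoms. The multiplier theorems are proved in section \ref{sec:mult}, and their optimality in section \ref{sec:sharp}.

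\section{Atoms and weak type estimates}\label{sec:atoms}

Let $\N_0\subset\cdots\subset\N_N=\N$ be von Neumann algebras with normal trace preserving conditional expectations $\E_l$, and let $\Delta_l=\E_l-\E_{l-1}$ for $1\le l\le N$.

\begin{defn}
Let $e\in\N$ be a projection of finite trace and $z\in L_1(\N)\cap L_2(\N)$ with $\E_0z=0$. We say that $z$ is column supported on $e$ if there are projections $e_l\in\N_l$, $e_l\le e$, such that $\Delta_lz=(\Delta_lz)e_{l-1}$ for all $l\geq1$. We say that $z$ is row supported on $e$ if $z^*$ is column supported on $e$.
\end{defn}

Such an element is a column, or row, atom when $\|z\|_2\le\tau(e)^{-1/2}$. The next lemma is Gundy's decomposition \cite{PR}, which rests on Cuculescu's projections \cite{Cuc}. We include a short proof of the form that we need.

\begin{lem}\label{lem:gundy}
Let $x\in L_1(\N)\cap L_2(\N)$ be positive with $\|x\|_1=1$, and let $u>0$. There are decreasing projections $q_l\in\N_l$ and elements $g,h\in L_1(\N)\cap L_2(\N)$ with $\E_0g=\E_0h=0$ such that
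$$q_{l-1}(\Delta_lx)q_{l-1}=\Delta_lg+\Delta_lh\quad(1\le l\le N),$$
$$\tau(1-q_N)\le\frac1u,\qquad\|g\|_2^2\le2u,\qquad\sum_l\|\Delta_lh\|_1\le2 .$$
\end{lem}

\begin{proof}
Put $x_l=\E_lx$, $q_{-1}=1$, and recursively
$$p_l=\un_{(u,\infty)}(q_{l-1}x_lq_{l-1}),\qquad q_l=q_{l-1}-p_l.$$
Let $y_l=q_lx_lq_l$ and $v_l=p_lx_lp_l$. Then $q_{l-1}x_lq_{l-1}=y_l+v_l$, $0\le y_l\le u$ and $v_l\ge up_l$. Since $\tau(v_l)=\tau(p_lx)$, we have $\tau(y_N)+\sum_{l=0}^N\tau(v_l)=1$. This gives $\tau(1-q_N)\le1/u$.

For $l\ge1$ define $\Delta_lg=y_l-\E_{l-1}y_l$ and $\Delta_lh=v_l-\E_{l-1}v_l$. The required identity follows from $\E_{l-1}(y_l+v_l)=y_{l-1}$, and the bound on $h$ is clear. Finally,
$$\|\Delta_lg\|_2^2=\|y_l\|_2^2-\|y_{l-1}-\E_{l-1}v_l\|_2^2\le\|y_l\|_2^2-\|y_{l-1}\|_2^2+2u\tau(v_l).$$
Summing over $l$ and using $\|y_N\|_2^2\le u\tau(y_N)$, we get $\|g\|_2^2\le2u$.
\end{proof}

Our operators will enlarge the supports of row atoms by a large factor $R$. The point of the following criterion is that only $\log R$ is lost.

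\begin{prop}\label{prop:criterion}
Let $A>0$, $R\ge1$, and let $S$ be a linear operator on $L_2(\N)$ with $S\E_0=0$. Assume that
\begin{enumerate}[\rm(1)]
\item $\|Sy\|_2\le A\|y\|_2$ for all $y\in L_2(\N)$;
\item $\|S\Delta_ly\|_1\le A\|\Delta_ly\|_1$ for all $l$ and all $y\in L_1(\N)\cap L_2(\N)$;
\item if $z$ is column or row supported on $e$, then
$$\|Sz\|_1\le A\,\tau(e)^{\frac12}\|z\|_2\quad\text{and}\quad\rk(Sz)\le R\,\tau(e).$$
\end{enumerate}
Then $\|Sx\|_{1,\infty}\le CA\log(2R)\|x\|_1$ for all $x\in L_1(\N)\cap L_2(\N)$, with an absolute constant $C$.
\end{prop}

\begin{proof}
We may assume that $A=1$, $x\ge0$ and $\|x\|_1=1$. Fix $u>0$ and let $I$ be the least integer with $2^I\ge R$. For $0\le i\le I$, let $q^i_l,g^i,h^i$ be given by Lemma \ref{lem:gundy} at the height $u_i=2^iu$.

As in the classical construction of atoms, we compare consecutive heights. Fix $1\le i\le I$, and put $w=g^i-g^{i-1}$ and $f_l=q_l^i\wedge q_l^{i-1}$. Then $\|w\|_2\le3u_i^{1/2}$ and $\tau(1-f_N)\le3/u_i$. Write
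$$w=\sum_lf_{l-1}(\Delta_lw)f_{l-1}+\sum_l(\Delta_lw)(1-f_{l-1})+\sum_l(1-f_{l-1})(\Delta_lw)f_{l-1}.$$
Compressing the identities of Lemma \ref{lem:gundy} at both heights by $f_{l-1}$, we get
$$f_{l-1}(\Delta_lw)f_{l-1}=f_{l-1}\Delta_l(h^{i-1}-h^i)f_{l-1}.$$
So the first sum consists of martingale differences whose $L_1$-norms add up to at most $4$. The other two sums are respectively column and row supported on $1-f_N$, and by orthogonality their $L_2$-norms are at most $\|w\|_2$. By (2) and (3),
\begin{equation}\label{eq:consecutive}
\|S(g^i-g^{i-1})\|_1\le4+6\sqrt3\le15.
\end{equation}

At the last height we have $x=\E_0x+g^I+h^I+z_c+z_r$, where
$$z_c=\sum_l(\Delta_lx)(1-q^I_{l-1}),\qquad z_r=\sum_l(1-q^I_{l-1})(\Delta_lx)q^I_{l-1}$$
are column and row supported on $1-q_N^I$. Therefore
$$Sx=Sg^0+S(g^I-g^0+h^I)+S(z_c+z_r).$$
The first term has squared $L_2$-norm at most $2u$. The second has $L_1$-norm at most $15I+2$, by \eqref{eq:consecutive} and (2). The third has rank at most $2R/u_I\le2/u$. Now \eqref{eq:subadd} yields $u\,\tau(|Sx|>2u)\le15I+6$.
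\end{proof}

\section{Multiplier theorems}\label{sec:mult}

We first treat symbols whose rotations span a finite dimensional space, with an estimate in terms of a Hilbert-valued symbol. General symbols are then decomposed into such pieces.

\subsection{Hilbert-valued symbols}

\begin{prop}\label{prop:finite}
Let $\sigma>\frac d2$. Assume that
$$m(k^{-1}\xi)=\sum_{\nu=1}^Ra_\nu(k)\,m_\nu(\xi),\qquad k\in K,\ \xi\ne0,$$
where the $a_\nu$ are Borel functions, the $m_\nu$ are continuous, and
$$\sum_\nu|a_\nu|^2\le1,\qquad\sum_\nu|m_\nu|^2\le A^2,\qquad\|m\|_{2,\sigma}\le A,\qquad\max_\nu\|m_\nu\|_{2,\sigma}\le RA .$$
Then $\|T_m\|_{\rm w}\lesssim A(\log2R)^5$.
\end{prop}

\begin{proof}
\emph{Step 1.} We reduce to finitely many scales and enlarge the algebra. Let $x\in L_1(\A)\cap L_2(\A)$. For a ball $B$ centered at $0$, the function $g\mapsto|B\cap\theta_gB|/|B|$ is continuous and positive definite, equals $1$ at the identity, and vanishes when $|b(g)|$ is large. Its multiplier is a contraction on $L_1(\A)$, and tends strongly to the identity on $L_2(\A)$ as $B$ grows. So we may assume that $b$ is bounded on the support of $\widehat x$.

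Take an integer $J\geq3$ with $|b|\le4^{J-1}$ on this support. Let
$$\psi=\varphi+\varphi(2^{-1}\cdot),\qquad F_j=m(4^j\cdot)\psi,\qquad m^J=\sum_{j=-J}^{J-3}F_j(4^{-j}\cdot).$$
Each $F_j$ is supported in $\{\frac12\le|\xi|\le4\}$, and $\|F_j\|_{H_2^\sigma}\lesssim A$. Since $m^J\to m$ boundedly and pointwise, it is enough to estimate $\|T_{m^J}x\|_{1,\infty}$ uniformly in $J$. From now on $-J\le j\le J-3$.

The group $G$ acts on the right on $\Omega=(\R/4^J\mathbb Z^d)\times K$ by
$$(t,k)g=(t+kb(g),\,k\alpha_g),$$
and it preserves the product of the Haar probability measures. Let $\N=\M\overline\otimes(L_\infty(\Omega)\rtimes G)$. We use the following standard facts; see \cite[Chapter X]{Tak}. As $G$ is unimodular, the dual weight is a trace, and $y\mapsto\widehat y$ identifies $L_2(\N)$ with $L_2(\Omega\times G;L_2(\M))$. The natural inclusion $\A\subset\N$ preserves the trace, and $L_2(\A)$ corresponds to the functions independent of $\omega\in\Omega$. For $f,f'\in L_\infty(\Omega)$,
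\begin{equation}\label{eq:module}
\widehat{fyf'}(\omega,g)=f(\omega)\,\widehat y(\omega,g)\,f'(\omega g).
\end{equation}
We will estimate $T_{m^J}x$ in $L_{1,\infty}(\N)$.

\medskip
\emph{Step 2.} We split the symbol along shifted grids. For $v\in\{0,\frac13\}^d$ choose smooth $\mathbb Z^d$-periodic functions $\chi_v\ge0$ with sum $1$, such that $\chi_v(t)=0$ whenever some coordinate of $t-v$ is within $\frac18$ of $\mathbb Z$. They exist because $\frac18+\frac18<\frac13$.

Fix $v$, and identify $\R/4^J\mathbb Z^d$ with the cube $Q^v=4^J(v+[0,1)^d)$. For $n\le J$, let $\D_n$ be the partition of $Q^v$ into cubes of the form $4^n(v+z+[0,1)^d)$, $z\in\mathbb Z^d$. These partitions are nested since $3v\in\mathbb Z^d$. For $t,t'\in Q^v$ and $k\in K$, put
$$\Phi_j(t,t',k)=\chi_v(4^{-j-3}t)\,F_j\big(4^{-j}k^{-1}(t'-t)\big).$$
If the first factor is nonzero, then $t$ is at distance at least $8\cdot4^j$ from the boundary of its cube in $\D_{j+3}$. If the second is nonzero, then $0<|t-t'|\le4\cdot4^j$. Hence $\Phi_j$ vanishes unless $t$ and $t'$ are distinct points of the same cube of $\D_{j+3}$.

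Suppose that $|b(g)|\le4^{J-1}$ and $(t,k)g=(t',k\alpha_g)$. Then
\begin{equation}\label{eq:symbol}
\Phi_j(t,t',k)=\chi_v(4^{-j-3}t)\,F_j(4^{-j}b(g)).
\end{equation}
This is obvious if $t+kb(g)\in Q^v$. Otherwise the right hand side vanishes by the preceding observation, and the left hand side vanishes because $|t-t'|\ge4^J-4^{J-1}$. The sum of \eqref{eq:symbol} over $v$ and $j$ is $m^J(b(g))$.

Let $[t]_n$ be the center of the cube of $\D_n$ containing $t$. For $i\ge0$ define
$$\Phi_{j,i}(t,t',k)=\Phi_j([t]_{j-i},[t']_{j-i},k),\qquad\Psi_{j,i}=\Phi_{j,i}-\Phi_{j,i-1},$$
where $\Phi_{j,-1}=0$. Then $\sum_{i\ge0}\Psi_{j,i}=\Phi_j$ uniformly, and:
\begin{enumerate}[\rm(a)]
\item $\Psi_{j,i}$ depends on $t,t'$ only through their cubes in $\D_{j-i}$;
\item $\Psi_{j,i}$ vanishes unless $t,t'$ lie in the same cube of $\D_{j+3}$ and in different cubes of $\D_{j-i}$.
\end{enumerate}
Regard indicators of cubes and functions of $k$ as elements of $L_\infty(\Omega)\subset\N$, and set
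\begin{equation}\label{eq:block}
S_{j,i}\,y=\sum_{Q,Q'\in\D_{j-i}}\Psi_{j,i}(Q,Q',\cdot)\,\un_Q\,y\,\un_{Q'} .
\end{equation}
By \eqref{eq:module}, this operator multiplies $\widehat y(\omega,g)$ by $\Psi_{j,i}(t,t',k)$, where $\omega=(t,k)$ and $\omega g=(t',k\alpha_g)$. Restoring the index $v$, we conclude that
\begin{equation}\label{eq:expansion}
T_{m^J}x=\sum_v\sum_{i\ge0}\sum_jS^v_{j,i}\,x\quad\text{in }L_2(\N).
\end{equation}

\medskip
\emph{Step 3.} We estimate a single scale. Fix $0<\e\le1$ with $\sigma-2\e>\frac d2$. We claim that
\begin{equation}\label{eq:single}
\sup|\Psi_{j,i}|\lesssim4^{-\e i}A\qquad\text{and}\qquad\|S_{j,i}\,y\|_1\lesssim4^{-\e i}A\,\|y\|_1 .
\end{equation}
By Fourier inversion, $\Phi_{j,i}(t,t',k)=\int_{\R}U_i(t,k)(\eta)\,V_i(t')(\eta)\,d\eta$, where
\begin{align*}
U_i(t,k)(\eta)&=\chi_v(4^{-j-3}[t]_{j-i})\,\langle\eta\rangle^{\sigma-\e}\,\widehat{F_j}(k^{-1}\eta)\,e^{-2\pi{\rm i}\,4^{-j}\eta\cdot[t]_{j-i}},\\
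V_i(t')(\eta)&=\langle\eta\rangle^{\e-\sigma}\,e^{2\pi{\rm i}\,4^{-j}\eta\cdot[t']_{j-i}}.
\end{align*}
When $i$ is replaced by $i-1$, the exponentials change by $O(4^{-\e i}\langle\eta\rangle^\e)$ and the cut-off changes by $O(4^{-i})$. Let $\|\cdot\|$ denote the supremum over $(t,k)$ of the $L_2(d\eta)$-norm, and put $U_{-1}=V_{-1}=0$. Then
$$\|U_i\|\lesssim A,\quad\|V_i\|\lesssim1,\quad\|U_i-U_{i-1}\|\lesssim4^{-\e i}A,\quad\|V_i-V_{i-1}\|\lesssim4^{-\e i}.$$
Thus $\Psi_{j,i}$ is the sum of two symbols of the form $\int UV\,d\eta$ with $\|U\|\,\|V\|\lesssim4^{-\e i}A$. This gives the first bound in \eqref{eq:single}.

For the second, let $U^\mu,V^\mu\in L_\infty(\Omega)$ be the coordinates of $U,V$ in a real orthonormal basis of $L_2(\R)$. The operator with symbol $\int UV\,d\eta$ is $y\mapsto\sum_\mu U^\mu yV^\mu$. Writing $y=y_1y_2$ with $\|y_1\|_2\|y_2\|_2=\|y\|_1$, we get
$$\sum_\mu\|U^\mu yV^\mu\|_1\le\Big(\sum_\mu\|U^\mu y_1\|_2^2\Big)^{\frac12}\Big(\sum_\mu\|y_2V^\mu\|_2^2\Big)^{\frac12}\le\|U\|\,\|V\|\,\|y\|_1 .$$
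This proves the claim.

Next, let $\Psi^\nu_{j,i}(t,t')$ be constructed like $\Psi_{j,i}$, with $m_\nu$ in place of $m$ and with $k$ equal to the identity. It satisfies (a) and (b). Since $\psi$ is radial,
\begin{equation}\label{eq:factor}
\Psi_{j,i}(t,t',k)=\sum_\nu a_\nu(k)\,\Psi^\nu_{j,i}(t,t').
\end{equation}
The pointwise hypothesis on $(m_\nu)$ gives $\sum_\nu|\Psi^\nu_{j,i}|^2\le4A^2$, while the proof of \eqref{eq:single} gives $|\Psi^\nu_{j,i}|\lesssim4^{-\e i}RA$. Hence
\begin{equation}\label{eq:hilbert}
\Big(\sum_\nu|\Psi_{j,i}^\nu|^2\Big)^{\frac12}\lesssim A_i,\qquad\text{where }A_i=A\min\{1,R^{\frac32}4^{-\e i}\}.
\end{equation}
Note that $4^{-\e i}A\le A_i$.

\medskip
\emph{Step 4.} We apply Proposition \ref{prop:criterion}. Fix $v$ and $i$, and let $j_1<\cdots<j_{N-1}$ be the indices $j$ lying in one residue class modulo $i+3$. Put
$$S=\sum_{l=1}^{N-1}S_{j_l,i},\qquad n_0=j_1-i,\qquad n_l=j_l+3,$$
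so that $n_{l-1}=j_l-i$. For $0\le l<N$, let $\N_l$ be the commutant in $\N$ of $\{\un_Q:Q\in\D_{n_l}\}$, and let $\N_N=\N$. This is an increasing filtration, with
$$\E_ly=\sum_{Q\in\D_{n_l}}\un_Q\,y\,\un_Q\qquad(l<N).$$
For $1\le l<N$, the symbol of $\Delta_l$ is the indicator of the set of pairs $(t,t')$ described in (b) for $j=j_l$. Therefore the symbols $\Psi_{j_l,i}$ have disjoint supports, and
$$S\E_0=0,\qquad S\Delta_N=0,\qquad S\Delta_l=S_{j_l,i}\Delta_l\quad(1\le l<N).$$
By \eqref{eq:single}, conditions (1) and (2) of Proposition \ref{prop:criterion} hold with a constant $\lesssim A_i$.

Let $z$ be column supported on $e$. The projections $\un_{Q'}$ with $Q'\in\D_{j_l-i}$ commute with $\N_{l-1}$. So \eqref{eq:block} shows that $S_{j_l,i}$ is a right $\N_{l-1}$-module map, whence $Sz=(Sz)e$. It follows that $\rk(Sz)\le\tau(e)$ and
$$\|Sz\|_1\le\tau(e)^{\frac12}\|Sz\|_2\lesssim A_i\,\tau(e)^{\frac12}\|z\|_2.$$

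Now let $z$ be row supported on $e$. The same argument is not available, since functions of $k$ need not commute with $\N_{l-1}$. Let $S^\nu$ be defined like $S$, from the symbols $\Psi^\nu_{j_l,i}$. For these symbols the coefficients in \eqref{eq:block} are scalars. The corresponding operators are thus left $\N_{l-1}$-module maps, and $S^\nu z=e\,S^\nu z$. By \eqref{eq:factor},
$$Sz=\sum_{\nu=1}^Ra_\nu\,e\,S^\nu z .$$
In particular, $\rk(Sz)\le R\,\tau(e)$. By the Cauchy-Schwarz inequality, the Plancherel formula and \eqref{eq:hilbert},
$$\|Sz\|_1\le\Big(\sum_\nu\|a_\nu e\|_2^2\Big)^{\frac12}\Big(\sum_\nu\|S^\nu z\|_2^2\Big)^{\frac12}\lesssim A_i\,\tau(e)^{\frac12}\|z\|_2 .$$
So (3) holds too, and $\|Sx\|_{1,\infty}\lesssim A_i\log(2R)\|x\|_1$.

There are $2^d$ values of $v$, and $i+3$ residue classes for each $i$. By \eqref{eq:expansion} and \eqref{eq:triangle},
$$\|T_{m^J}x\|_{1,\infty}\lesssim A\log(2R)\Big(\sum_{i\ge0}(i+3)\min\{1,R^{\frac34}2^{-\e i}\}\Big)^2\|x\|_1\lesssim A(\log2R)^5\|x\|_1 .\qedhere$$
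\end{proof}

\subsection{General symbols}

We can now prove our first main result.

\begin{thm}\label{thm:main}
Let $G$ be a unimodular group with a $d$-dimensional cocycle, and let $\sigma>\frac d2$.
\begin{enumerate}[\rm(1)]
\item If $d\ge2$ and $\rho>d-\frac32$, then
$$\|T_m\|_{\rm w}\lesssim\|m\|_{2,\sigma}+\sup_{r>0}\|m(r\cdot)\|_{H_2^\rho(\Sp)},$$
with a constant independent of the group and of the cocycle.
\item If the identity component of $K$ is abelian, then $\|T_m\|_{\rm w}\lesssim\|m\|_{2,\sigma}$, with a constant that may also depend on the number of components of $K$.
\end{enumerate}
\end{thm}

\begin{proof}
In each case we normalize the right hand side to be $1$.

\emph{Step 1.} We begin with a reduction common to both cases. Let $H$ be a closed subgroup of $O(d)$ such that $K$ is covered by distinct cosets $\kappa_1H,\dots,\kappa_cH$. Let $(\Lambda_r)_r$ be disjoint nonempty finite sets of irreducible representations of $H$, whose union contains all those occurring in $L_2(\R)$. Put $R_r=\sum_{\pi\in\Lambda_r}(\dim\pi)^2$ and
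$$P_rm(\xi)=\sum_{\pi\in\Lambda_r}\dim\pi\int_H\overline{{\rm tr}\,\pi(h)}\;m(h^{-1}\xi)\,dh .$$
The operator $P_r$ is an orthogonal projection on every $H_2^\sigma(\R)$. It commutes with dilations and with multiplication by radial functions. Moreover, $h\mapsto P_rm(h^{-1}\xi)$ is the orthogonal projection of $h\mapsto m(h^{-1}\xi)$ onto the span $W_r\subset L_2(H)$ of the coefficients of the representations in $\Lambda_r$.

We claim that the conclusion holds if $\sum_rR_r^{-\gamma}<\infty$ for all $\gamma>0$ and if, for some $\delta>0$,
\begin{equation}\label{eq:orbit}
\sup_{\xi\ne0}\int_H|P_rm(h^{-1}\xi)|^2dh\lesssim R_r^{-1-\delta}.
\end{equation}
Indeed, \eqref{eq:orbit} gives $\|(P_rm)(2^j\cdot)\varphi\|_2\lesssim R_r^{-1/2}$, and we also have $\|P_rm\|_{2,\sigma}\le1$. Fix $\frac d2<\sigma'<\sigma$. By H\"older's inequality on the Fourier side,
\begin{equation}\label{eq:decay}
\|P_rm\|_{2,\sigma'}\lesssim R_r^{-\frac12(1-\frac{\sigma'}\sigma)}.
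\end{equation}
In particular, $\sum_rP_rm$ converges uniformly to $m$.

By the Peter-Weyl theorem, $W_r$ has an orthonormal basis $(w_\nu)_{\nu\le R_r}$ with $\sum_\nu|w_\nu|^2=R_r$ everywhere. For $1\le\iota\le c$, define
\begin{align*}
a_{\iota,\nu}(k)&=R_r^{-\frac12}w_\nu(\kappa_\iota^{-1}k)\ \text{ if }k\in\kappa_\iota H,\qquad a_{\iota,\nu}(k)=0\ \text{ otherwise},\\
m_{\iota,\nu}(\xi)&=R_r^{\frac12}\int_HP_rm(h^{-1}\kappa_\iota^{-1}\xi)\,\overline{w_\nu(h)}\,dh .
\end{align*}
Then $P_rm(k^{-1}\xi)=\sum_{\iota,\nu}a_{\iota,\nu}(k)m_{\iota,\nu}(\xi)$ for $k\in K$, and
$$\sum_{\iota,\nu}|a_{\iota,\nu}|^2=1,\qquad\sum_{\iota,\nu}|m_{\iota,\nu}|^2\lesssim cR_r^{-\delta},\qquad\|m_{\iota,\nu}\|_{2,\sigma'}\le R_r^{\frac12}\|P_rm\|_{2,\sigma'}.$$
In view of \eqref{eq:decay}, Proposition \ref{prop:finite} applies to $P_rm$ with the order $\sigma'$, with $R=cR_r$, and with $A\lesssim c^{1/2}R_r^{-\delta'}$ for some $\delta'>0$. Thus $\sum_r\|T_{P_rm}\|_{\rm w}^{1/2}<\infty$, and the claim follows from \eqref{eq:triangle}.

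\medskip
\emph{Step 2.} To prove (1), take $H=O(d)$ and $\Lambda_r=\{\mathcal H_n:2^r\le1+n<2^{r+1}\}$ for $r\ge0$. Then $R_r\approx2^{r(2d-3)}$ and
$$\int_H|P_rm(h^{-1}\xi)|^2dh=\big\|P_rm(|\xi|\,\cdot)\big\|_{L_2(\Sp)}^2\le2^{-2r\rho}.$$
Since $2\rho>2d-3$, this is \eqref{eq:orbit}.

\medskip
\emph{Step 3.} To prove (2), let $H$ be a maximal torus of $SO(d)$ containing the identity component of $K$. In suitable orthonormal coordinates, $H=SO(2)^q$ with $q=[\frac d2]$, acting on $(\mathbb R^2)^q\times\mathbb R^{d-2q}$.

We first consider one plane. For $s>1$, the map sending $F$ to the function $h\mapsto F(h^{-1}\xi)$ is bounded from $H_2^s(\mathbb R^2)$ to $H_2^{s-1/2}(SO(2))$, uniformly in $|\xi|\le2$. For $\xi=0$ this is the Sobolev embedding. Otherwise let $a=|\xi|$, and write $F=F_1+F_2$ with $\widehat{F_1}=\widehat F\,\un_{\{|\eta|\le1/a\}}$. Every derivative of $F_1(a\cdot)$ is bounded by a multiple of $\|\widehat F\|_1\lesssim\|F\|_{H_2^s}$. The spectrum of $F_2(a\cdot)$ lies in $\{|\eta|\ge1\}$, so
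$$\|F_2(a\cdot)\|_{H_2^s}\lesssim a^{s-1}\|F\|_{H_2^s}\lesssim\|F\|_{H_2^s}.$$
The trace theorem on the unit circle now gives the assertion.

Choose $\delta>0$ with $\frac d2(1+\delta)\le\sigma$. Then $H_2^\sigma(\R)$ embeds into the Hilbert tensor product of $q$ copies of $H_2^{1+\delta/2}(\mathbb R^2)$ and, if $d$ is odd, one copy of $H_2^{(1+\delta)/2}(\mathbb R)$. We take the tensor product of the planar maps, together with a point evaluation when $d$ is odd. If $c_n(F,\xi)$ denote the Fourier coefficients of $h\mapsto F(h^{-1}\xi)$ on $H$, we obtain
\begin{equation}\label{eq:torus}
\sum_{n\in\mathbb Z^q}|c_n(F,\xi)|^2\prod_{l=1}^q(1+|n_l|)^{1+\delta}\lesssim\|F\|^2_{H_2^\sigma(\R)},\qquad|\xi|\le2.
\end{equation}
For $r\in\mathbb N_0^q$, let $\Lambda_r$ consist of the characters $n$ with $2^{r_l}\le1+|n_l|<2^{r_l+1}$ for all $l$. Then $R_r\approx2^{r_1+\cdots+r_q}$. Apply \eqref{eq:torus} to $F=m(2^j\cdot)\varphi$ at the point $2^{-j}\xi$, for the at most two values of $j$ with $\varphi(2^{-j}\xi)\ne0$. This gives \eqref{eq:orbit} and completes the proof.
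\end{proof}

\begin{cor}\label{cor:cases}
We have $\|T_m\|_{\rm w}<\infty$ in each of the following cases:
\begin{enumerate}[\rm(1)]
\item $\|m\|_{2,\sigma}<\infty$ for some $\sigma>\max\{\frac d2,d-1\}$;
\item $d\ge3$, $m$ is of class $C^{d-1}$ away from $0$, and $|D^\gamma m(\xi)|\lesssim|\xi|^{-|\gamma|}$ for $|\gamma|\le d-1$;
\item $m$ is radial and $\|m\|_{2,\sigma}<\infty$ for some $\sigma>\frac d2$;
\item $G$ is discrete with no nonabelian free subgroup, for instance discrete and amenable, and $\|m\|_{2,\sigma}<\infty$ for some $\sigma>\frac d2$.
\end{enumerate}
\end{cor}

\begin{proof}
If $d=1$, then $K$ is finite and Theorem \ref{thm:main} (2) applies. Let $d\ge2$. In the first three cases \eqref{eq:hyp} holds. For (1), use the trace theorem with $\rho=\sigma-\frac12$. For (2), take $\sigma=\rho=d-1$. For (3), note that $m$ is bounded and constant on spheres.

In case (4), $\alpha(G)$ has no nonabelian free subgroup either. By the Tits alternative \cite{Tits}, a linear group in characteristic zero with this property has a solvable subgroup of finite index. So the identity component of $K$ is compact, connected and solvable, hence abelian.
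\end{proof}

\subsection{Multipliers on $L_p$}

For a fixed $p$ we measure smoothness in the H\"older-Zygmund scale:
$$\|m\|_{\infty,\sigma}=\sup_{j\in\mathbb Z}\|m(2^j\cdot)\varphi\|_{B^\sigma_{\infty,\infty}(\R)}.$$

\begin{cor}\label{cor:Lp}
Let $d\ge3$, $1<p<\infty$ and $\sigma>(2d-3)|\frac12-\frac1p|$. If $\|m\|_{\infty,\sigma}<\infty$, then $T_m$ is completely bounded on $L_p(\LG)$.
\end{cor}

\begin{proof}
By duality we may assume $p<2$, the case $p=2$ being trivial. Let $(F_{j,i})_{i\ge0}$ be the inhomogeneous Littlewood-Paley pieces of $m(2^j\cdot)\varphi$. Choose $\widetilde\varphi\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ on the support of $\varphi$, and put $m_i=\sum_j(\widetilde\varphi F_{j,i})(2^{-j}\cdot)$. Then $m=\sum_im_i$ uniformly, and for every $\gamma$,
$$|\xi|^{|\gamma|}|D^\gamma m_i(\xi)|\le C_\gamma2^{i(|\gamma|-\sigma)}.$$
Let $\beta>d-\frac32$, so that also $\beta>\frac d2$. Interpolating between integer orders and applying Theorem \ref{thm:main} (1), we get $\|T_{m_i}\|_{\rm w}=O(2^{i(\beta-\sigma)})$. The norm of $T_{m_i}$ on $L_2(\A)$ is $O(2^{-i\sigma})$. By real interpolation, its norm on $L_p(\A)$ is $O(2^{i(\beta(2/p-1)-\sigma)})$, uniformly in $\M$. These bounds are summable when $\beta$ is close to $d-\frac32$.
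\end{proof}

\section{Optimality of the smoothness}\label{sec:sharp}

The exponent $2d-3$ entered the last section as the growth rate of $\sum_{n\le L}D_n^2$. We now show that it cannot be avoided. In this section $d\ge3$, and $G$ is any discrete group with a cocycle such that $\{\theta_g:g\in G\}$ is a dense subgroup of $\R\rtimes SO(d)$. One may take $G=\mathbb Q^d\rtimes SO_d(\mathbb Q)$, or a free group mapping onto it.

The example will consist of many rotated copies of one spherical polynomial, each placed at its own scale. We first construct the polynomial.

\begin{lem}\label{lem:matrix}
Let $1<p<2$, $\e>0$ and $L\in\mathbb N$. There exist $f\in\bigoplus_{L\le n<2L}\mathcal H_n$ with $\|f\|_\infty\lesssim L^\e$, an integer $P$, and points $k_i,h_j\in SO(d)$, $y_j\in\Sp$ $(1\le i,j\le P)$, such that
$$\frac1P\Big\|\big[f(h_j^{-1}k_i^{-1}y_j)\big]_{i,j}\Big\|_{S_p}\gtrsim L^{(2d-3)(\frac1p-\frac12)}.$$
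Here $S_p$ is the Schatten class.
\end{lem}

\begin{proof}
Let $Y_1,\dots,Y_D$ be the union of real orthonormal bases of the spaces $\mathcal H_n$, $L\le n<2L$. Then $D\approx L^{d-1}$ and $\sum_aY_a^2=D$ on $\Sp$. Fix $q\ge2$ with $(d-1)/q\le\e$. By Khintchine's inequality, for some choice of signs the function $f=D^{-1/2}\sum_a\pm Y_a$ satisfies $\|f\|_q\le\sqrt q$. By Bernstein's inequality, $|f|\ge\frac12\|f\|_\infty$ on a cap of radius comparable to $1/L$. Hence $\|f\|_\infty\lesssim L^\e$. The component $f_n$ of $f$ in $\mathcal H_n$ satisfies $\|f_n\|_2^2=D_n/D$.

Let $M:L_2(SO(d)\times\Sp)\to L_2(SO(d))$ be the integral operator with kernel
$$M(k;h,y)=f(h^{-1}k^{-1}y),$$
and let $\pi_n$ be the representation of $SO(d)$ on $\mathcal H_n$. By Schur's lemma, the kernel of $MM^*$ at $(k,k')$ is
$$\sum_{L\le n<2L}\int_{SO(d)}\langle\pi_n(kh)f_n,\pi_n(k'h)f_n\rangle\,dh=\frac1D\sum_{L\le n<2L}{\rm tr}\,\pi_n(k'^{-1}k).$$
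The kernels $D_n{\rm tr}\,\pi_n(k'^{-1}k)$ define mutually orthogonal projections of rank $D_n^2$. So the nonzero singular values of $M$ are $(DD_n)^{-1/2}\approx L^{-(2d-3)/2}$, with multiplicity $D_n^2$. Their total number is comparable to $L^{2d-3}$, and
$$\|M\|_{S_p}\approx L^{(2d-3)(\frac1p-\frac12)}.$$

The kernel of $M$ is a finite sum of products of a continuous function of $k$ and a continuous function of $(h,y)$. Its Schatten norm is thus a continuous function of the two corresponding Gram matrices. It remains to replace the two probability measures by weakly close uniform measures on $P$ points, and this turns $M$ into the normalized matrix in the statement.
\end{proof}

\begin{thm}\label{thm:sharp}
Let $1<p<\infty$ and $0<\sigma<(2d-3)|\frac12-\frac1p|$. There is a bounded function $m\in C^\infty(\R)$ with
$$\|m\|_{\infty,\sigma}+\|m\|_{2,\sigma+\frac12}<\infty$$
such that $T_m$ is not completely bounded on $L_p(\LG)$.
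\end{thm}

\begin{proof}
By duality we may assume $p<2$. Put $\sigma_p=(2d-3)(\frac1p-\frac12)$ and fix $0<\e<\sigma_p-\sigma$. Let $\zeta$ be a smooth function supported in $[-\frac14,\frac14]$ with $\zeta(0)=1$. For each $L\in\mathbb N$ take the data of Lemma \ref{lem:matrix}, and choose radii $r_1,\dots,r_P$ among the positive powers of $16$. We require all the radii, for all values of $L$, to be distinct. Define
$$m_L(\xi)=\sum_{j=1}^P\zeta\Big(L\Big(\frac{|\xi|}{r_j}-1\Big)\Big)\,f\Big(\frac{h_j^{-1}\xi}{|\xi|}\Big),\qquad m=\sum_{L\geq1}L^{-\sigma-\e}m_L .$$
By Bernstein's inequality, $|\xi|^{|\gamma|}|D^\gamma m_L(\xi)|\le C_\gamma L^{|\gamma|+\e}$ for every $\gamma$. Moreover, for each $l\in\mathbb Z$ the support of $m_L(2^l\cdot)\varphi$ has measure $O(1/L)$. Interpolating between integer orders, we get
$$\|m_L\|_{\infty,\sigma}+\|m_L\|_{2,\sigma+\frac12}\lesssim L^{\sigma+\e}.$$
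Each annulus $\{2^{l-1}\le|\xi|\le2^{l+1}\}$ meets at most one of the shells that carry $m$. Hence $m$ has the required regularity.

Fix $L$. For any $g_i,g_j'\in G$, the element
$$x=\frac1P\sum_{i,j=1}^Pe_{ij}\otimes\lambda(g_i^{-1}g_j')$$
of $M_P\otimes\LG$ is obtained from the rank one projection $\frac1P\sum_{i,j}e_{ij}\otimes1$ by multiplying on both sides by diagonal unitaries. The same unitaries relate $T_mx$ to a scalar matrix; this is the easy direction of the transference in \cite{NR}. Thus
$$\|x\|_p=1,\qquad\|T_mx\|_p=\frac1P\Big\|\big[m(b(g_i^{-1}g_j'))\big]_{i,j}\Big\|_{S_p}.$$
By density, we can let $\theta_{g_i}$ tend to the rotation $k_i$, and $\theta_{g_j'}$ to the translation by $r_jy_j$. Then $b(g_i^{-1}g_j')=\theta_{g_i}^{-1}\theta_{g_j'}(0)$ tends to $r_jk_i^{-1}y_j$, and
$$m(r_jk_i^{-1}y_j)=L^{-\sigma-\e}f(h_j^{-1}k_i^{-1}y_j).$$
By Lemma \ref{lem:matrix}, the completely bounded norm of $T_m$ on $L_p(\LG)$ is at least a constant times $L^{\sigma_p-\sigma-\e}$. Letting $L\to\infty$ finishes the proof.
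\end{proof}

So the order in Corollary \ref{cor:Lp} is sharp. Letting $p\to1$ gives the same conclusion for the weak type estimates.

\begin{cor}
Let $d\ge3$. The bound $d-\frac32$ in Theorem \ref{thm:main} {\rm(1)} and the bound $d-1$ in Corollary \ref{cor:cases} {\rm(1)} cannot be replaced by smaller numbers. In Corollary \ref{cor:cases} {\rm(2)}, $d-2$ derivatives do not suffice. In particular, Mikhlin's condition of order $[\frac d2]+1$ does not suffice when $d\ge5$.
\end{cor}

\begin{proof}
Let $d-2<\sigma<d-\frac32$, and take $m$ from Theorem \ref{thm:sharp} with $p$ close to $1$. Then $\|m\|_{2,\sigma+1/2}<\infty$ with $\sigma+\frac12>\frac d2$. By the trace theorem, $\sup_r\|m(r\cdot)\|_{H_2^\sigma(\Sp)}<\infty$. Since $\|m\|_{\infty,\sigma}<\infty$, $m$ also satisfies Mikhlin's condition of order $d-2$. If $\|T_m\|_{\rm w}$ were finite, interpolation with $L_2$ would make $T_m$ completely bounded on $L_p(\LG)$, which is false. It remains to let $\sigma\to d-\frac32$.
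\end{proof}

\begin{rmk}
Matrix coefficients are not essential in these examples. Let $\mathfrak S_\infty$ be the group of finitely supported permutations of $\mathbb N$. Its von Neumann algebra is a ${\rm II}_1$ factor, so it contains every matrix algebra. If we pull the cocycle back to $G\times\mathfrak S_\infty$, the symbol of Theorem \ref{thm:sharp} gives a multiplier that is not even bounded on $L_p(\mathcal L(G\times\mathfrak S_\infty))$.
\end{rmk}

\end{document}
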